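# Almost reducibility by counting dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the quantitative almost reducibility theorem of Han and Schlag, and of their localization theorem on the strip. The main step is that $6K+2$ homogeneous linear equations in $6K+3$ unknowns have a nonzero solution. The proof applies to every subcritical analytic $\mathrm{SL}(2,\mathbb R)$ cocycle. One further page gives Avila's almost reducibility theorem for all irrational frequencies at once.

## 1. Introduction

Let $\alpha$ be irrational, let $\mathbb T=\mathbb R/\mathbb Z$, and let $A:\mathbb T\to \mathrm{SL}(2,\mathbb R)$ be analytic. Put
$$A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad L(y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\log|A_n(x+iy)|\,dx .$$
We call $A$ *subcritical of width* $\gamma>0$ if it is holomorphic for $2\pi|\mathrm{Im}\,z|<\gamma$ and $L(y)=0$ for $2\pi|y|<\gamma$. Avila's almost reducibility conjecture [A1], now a theorem, says that such a cocycle can be analytically conjugated arbitrarily close to a constant.

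Write $\|t\|=\operatorname{dist}(t,\mathbb Z)$. The condition $\beta(\alpha)=0$ means that $\|k\alpha\|\ge e^{-o(|k|)}$.

### Previous results

- Avila and Jitomirskaya [AJ] treated Diophantine $\alpha$, for small analytic potentials and for the subcritical almost Mathieu operator. They introduced the route through almost localization of the dual operator.
- Avila proved the conjecture for $\beta(\alpha)>0$ in [A2] and, by a different method, for $\beta(\alpha)=0$ in [A3]. The latter proof uses his global theory, the quantitative continuity estimates of Bourgain and Jitomirskaya, a Brownian motion argument and Kotani-type estimates.
- Ge [G] and Han and Schlag [HS] gave duality proofs for $\beta(\alpha)=0$ and Schrödinger cocycles with trigonometric polynomial potentials.

The theorem in [HS] is quantitative. Its proof bounds minors of a block Jacobi matrix by exterior powers of the dual cocycle and deduces decay of Green's functions. It then builds the conjugacy using a corona theorem and a polynomial growth bound for $A_n$.

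### Statements

Let $e(x)=e^{2\pi ix}$ and $e_k(x)=e(kx)$, and let $R_\theta$ be the rotation by $2\pi\theta$. For a formal Fourier series $f=\sum\hat f(k)e_k$ with scalar, vector or matrix coefficients, and for any real $s$, put
$$\|f\|_s=\sum_k|\hat f(k)|\,e^{s|k|}.$$
Here $|\cdot|$ is the Euclidean or operator norm. For $s\ge0$, this norm dominates the supremum of $|f|$ on the strip $S_s=\{2\pi|\mathrm{Im}\,z|\le s\}$.

A *wave* of *phase* $\theta\in\mathbb R$ is a $\mathbb C^2$-valued formal series $U$ with $|\hat U(k)|\le C_0(1+|k|)$ for some $C_0$, and
$$A(x)U(x)=e(\theta)U(x+\alpha).$$
It is *normalized* if $|\hat U(k)|\le|\hat U(0)|=1$ for all $k$. Every subcritical cocycle has a normalized wave (§2).

An integer $k$ is an *$\varepsilon$-resonance* of $\theta$ if
$$\|2\theta-k\alpha\|=\min_{|l|\le |k|}\|2\theta-l\alpha\|\le e^{-\varepsilon|k|}.$$
List the resonances as $n_0=0,n_1,\dots$ by increasing modulus, and put $\ell_j=\|2\theta-n_j\alpha\|$. If $n_j$ is the last one, put $n_{j+1}=\infty$.

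**Theorem A.** *Let $\beta(\alpha)=0$, let $A$ be subcritical of width $\gamma$, and let $0<\varepsilon\le\gamma/100$. Let $U$ be a wave of phase $\theta$ with $|\hat U(0)|=1$.*

*(a) If $|m|$ is large and $3|n_j|<|m|<|n_{j+1}|/3$ for some $j$, then $|\hat U(m)|\le e^{-\gamma|m|/10}$.*

*(b) Let $U$ be normalized. For every large $j$ with $n_{j+1}$ finite, there is an analytic $W:\mathbb T\to\mathrm{SL}(2,\mathbb R)$ such that, for one choice of sign,*
$$|\deg W|\le3|n_j|,\qquad \|W\|_\varepsilon\le\ell_j^{-4},\qquad \|W(\cdot+\alpha)^{-1}AW-R_{\mp\theta}\|_\varepsilon\le e^{-\gamma|n_{j+1}|/100}.\tag{1}$$

*The thresholds depend only on $\alpha,A,\gamma,\varepsilon,C_0$.*

Now let $v$ be a real trigonometric polynomial of degree $d\ge1$, let $E\in\mathbb R$, and put
$$A=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},\qquad(\hat H_\theta u)_k=\sum_{|l|\le d}\hat v(l)u_{k-l}+2\cos(2\pi(\theta+k\alpha))\,u_k .$$
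Let $\hat A(\theta)$ be the $2d\times2d$ one-step transfer matrix of $\hat H_\theta u=Eu$. Its Lyapunov exponents are $\hat L_1\ge\dots\ge\hat L_{2d}$. By the usual symplectic symmetry, $\hat L_{2d+1-j}=-\hat L_j$.

**Corollary B** ([HS, Theorems 1.2 and 1.7]). *Let $\beta(\alpha)=0$.*

*(a) Suppose that $L(0)=0$ and that the right derivative of $L$ at $0$ vanishes. Then $\hat L_d>0$, and there are $\theta,u$ with $\hat H_\theta u=Eu$ and $|u_k|\le u_0=1$. For any such $\theta$ and any $0<\varepsilon\le\hat L_d/100$, the conclusion of Theorem A(b) holds with $\gamma=\hat L_d$.*

*(b) If $\|2\theta-k\alpha\|\ge e^{-o(|k|)}$ as $|k|\to\infty$, then $\hat H_\theta$ has pure point spectrum with exponentially decaying eigenfunctions in $\{E:\hat L_d>0\}$.*

Part (a) contains the main theorem of [HS], with their absolute constant equal to $4$. They take $\varepsilon<\hat L_d/(30\sum_{j\le d}\hat L_j+100C_3d)$ with $C_3\ge1$, work on a strip $S_\delta$ with $\delta\le\varepsilon/25$, and obtain the error $e^{-\hat L_d|n_{j+1}|/300}$.

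The sign in (1) is also present in [HS]. They write $R_{-\theta}$ after assuming, at each $j$ and without loss of generality, that a certain determinant is positive. This amounts to choosing between $(\theta,u_k)$ and $(-\theta,\overline{u_{-k}})$, which satisfy the same hypotheses with the same $|n_j|$ and $\ell_j$.

The next theorem has no condition on $\alpha$. In particular it covers phases with finitely many resonances, where a statement about large $j$ is empty.

**Theorem C** (Avila [A2, A3]). *Let $\alpha$ be any irrational, and let $A$ be subcritical of width $\gamma$. There is a sequence of holomorphic $\mathrm{SL}(2,\mathbb C)$-valued maps $W$ on the interior of $S_{\gamma/100}$, real on $\mathbb R$ and with $W(z+1)=\pm W(z)$, such that $W(z+\alpha)^{-1}A(z)W(z)$ converges uniformly to a constant rotation.*

### What is new

The contribution is the proof, which also extends the estimates of [HS] to all analytic cocycles. Lemma 2 says that waves with different phases are quantitatively linearly independent.

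- Applied to three waves, it gives almost localization by a dimension count.
- Applied to two waves, it gives the determinant bound needed for the conjugacy.

Theorem A uses no Green's functions, dual cocycles, large deviations, global theory or corona theorem. Beyond textbook analysis, Theorems A and C use only the uniform upper bound in the subadditive ergodic theorem. Section 5 identifies $\gamma$ with $\hat L_d$, and states the standard results it needs.

Interpolation along orbits goes back to Jitomirskaya [J]. Lemma 3 and the idea of conjugating by a truncated wave come from [AJ]. The dimension count is modelled on the auxiliary polynomials of Diophantine approximation.

## 2. Waves and interpolation

Let $A$ be subcritical of width $\gamma$, and fix
$$h=0.99\,\gamma,\qquad a=\gamma/10,\qquad r=\gamma/100 .$$
Let $\Pi_Kf$ be the part of $f$ with $|k|\le K$. Let $\bar f$ be the series with coefficients $\overline{\hat f(-k)}$, and define $\mathrm{Re}\,f$ and $\mathrm{Im}\,f$ accordingly. For $s$ of either sign,
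$$\|fg\|_s\le\|f\|_{|s|}\|g\|_s .$$

For a continuous cocycle over an irrational rotation, $\limsup\frac1n\log\sup_x|A_n(x)|$ is at most the Lyapunov exponent [F]. Apply this on the lines $2\pi\,\mathrm{Im}\,z=\pm h'$, where $h<h'<\gamma$. Cauchy's estimates then give $\|A_n\|_h\le e^{o(n)}$. The same holds for $A_n^{-1}$, since $\det A_n=1$.

Define $Tf(x)=A(x-\alpha)f(x-\alpha)$, so that $T^nf(x+n\alpha)=A_n(x)f(x)$. Let $|Q|_1$ be the sum of the moduli of the coefficients of a polynomial $Q$. Then
$$\|Q(T)f\|_s\le e^{o(N)}|Q|_1\|f\|_s\qquad(|s|\le h,\ \deg Q\le3N).\tag{2}$$

The wave equation reads $TU=e(\theta)U$. If $U$ has phase $\theta$, then $e_kU$ has phase $\theta-k\alpha$, and $\bar U$ has phase $-\theta$.

**Normalized waves exist.** Let $T$ act on the series with bounded coefficients, with the supremum norm on coefficients. Since $\|T^{\pm n}\|\le e^{o(n)}$, its spectrum lies in the unit circle and therefore consists of approximate eigenvalues. Take a sequence of approximate eigenvectors of norm one. Multiply each by a suitable $e_k$, so that the modulus of its zeroth coefficient tends to $1$. This only rotates the eigenvalue. Along a subsequence the eigenvalues and all the coefficients converge, and the limit is a normalized wave.

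**Scales.** Call an infinite set of positive integers $N$ *admissible* if, along it,
$$\sum_{k=1}^N\frac{\rho^k}{\|k\alpha\|}=o(N)\qquad\text{for every }0<\rho<1.\tag{3}$$
This implies $\|k\alpha\|\ge e^{-o(N)}$ for $0<|k|\le N$. Below, $N$ and $M$ tend to infinity through an admissible set. If $\beta(\alpha)=0$, the sums in (3) are bounded, so the set of all positive integers is admissible. Other admissible sets appear only in §6.

A *string* is a set $\Lambda=\{e(\phi+k\alpha):0\le k<n\}$ with $\phi\in\mathbb R$.

**Lemma 1.** *Let $\Lambda$ be a string of at most $N$ points, and let $P(z)=\prod_{\lambda\in\Lambda}(z-\lambda)$. Uniformly in $\Lambda$, $\lambda\in\Lambda$ and $z\in\mathbb C$,*
$$|P|_1\le e^{o(N)},\qquad|P(z)|\ge e^{-o(N)}\operatorname{dist}(z,\Lambda),\qquad|Q_\lambda|_1\le e^{o(N)},$$
*where $Q_\lambda(z)=P(z)/((z-\lambda)P'(\lambda))$ is the Lagrange polynomial.*

*Proof.* We may take $\phi=0$. Put $\omega=e(\alpha)$. As in Hardy and Littlewood [HL], consider the formal series
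$$\mathcal E(z)=\exp\sum_{k\ge1}\frac{z^k}{k(1-\omega^k)}=\sum_{m\ge0}c_mz^m .$$
It satisfies $\mathcal E(\omega z)=(1-z)\mathcal E(z)$. Hence
$$c_m=\prod_{k=1}^m\frac1{1-\omega^k},\qquad\prod_{k=0}^{n-1}(1-\omega^kz)=\frac{\mathcal E(\omega^nz)}{\mathcal E(z)}=\exp\sum_{k\ge1}\frac{(\omega^{nk}-1)z^k}{k(1-\omega^k)} .$$

Since $|1-\omega^k|\ge4\|k\alpha\|$, both exponentials are majorized coefficientwise, up to order $N$, by $\exp\sum_{k\le N}z^k/\|k\alpha\|$. For every $\rho\in(0,1)$, the coefficients of this majorant up to order $N$ sum to at most
$$\rho^{-N}\exp\sum_{k\le N}\rho^k/\|k\alpha\| .$$
By (3), they therefore sum to at most $e^{o(N)}$.

This gives $|P|_1\le e^{o(N)}$ and $|P'(\omega^k)|^{-1}=|c_kc_{n-1-k}|\le e^{o(N)}$. The second claim follows from $1/P(z)=\sum_\lambda1/(P'(\lambda)(z-\lambda))$. The third follows from $|P/(z-\lambda)|_1\le N|P|_1$. ∎

**Lemma 2 (independence).** *Let $U_0,\dots,U_s$ be waves with phases $\theta_0,\dots,\theta_s$, where $s\in\{1,2\}$. Let $p_0,\dots,p_s$ be scalar trigonometric polynomials of degree at most $K<N/2$. Put*
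$$\eta=\min\{\|\theta_0-\theta_i+l\alpha\|:\ 1\le i\le s,\ |l|\le2K\}.$$
*Then, for $|k|\le K$,*
$$\eta^s\,|\hat p_0(k)|\,|\hat U_0(0)|\le e^{h|k|+o(N)}\Big\|\sum_ip_iU_i\Big\|_{-h}.$$

*Proof.* Assume $\eta>0$. The series $p_iU_i$ is a sum of eigenvectors of $T$ with eigenvalues in the string $\Lambda_i=\{e(\theta_i-l\alpha):|l|\le K\}$. Let $P_i$ be the polynomial of $\Lambda_i$, let $\lambda=e(\theta_0-k\alpha)\in\Lambda_0$, and put
$$Q=Q_\lambda\prod_{i=1}^s\frac{P_i}{P_i(\lambda)} .$$
Then $Q(\lambda)=1$, and $Q$ vanishes at all the other eigenvalues. So
$$Q(T)\sum_i p_iU_i=\hat p_0(k)\,e_kU_0 .$$
By Lemma 1, $|Q|_1\le e^{o(N)}\eta^{-s}$. Now use (2) and $\|e_kU_0\|_{-h}\ge e^{-h|k|}|\hat U_0(0)|$. ∎

**Lemma 3 (no small values).** *Let $Y$ be a $\mathbb C^2$-valued trigonometric polynomial, and let $z\in S_h$, $\theta\in\mathbb R$ and $K<N/2$. Suppose that $|TY-e(\theta)Y|\le\tau$ and $|Y-\Pi_KY|\le\tau$ on the line $z+\mathbb R$. Then*
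$$|\hat Y(0)|\le e^{o(N)}(|Y(z)|+\tau).$$

*Proof.* Iterating the first hypothesis gives $|Y(z+m\alpha)|\le e^{o(N)}(|Y(z)|+\tau)$ for $0\le m\le N$. By the second, $|\Pi_KY(z+m\alpha)|$ obeys the same bound. Let $\sum q_mt^m$ be the Lagrange polynomial of the string $\{e(k\alpha):|k|\le K\}$ at the node $1$. Then
$$\hat Y(0)=\sum_mq_m\,\Pi_KY(z+m\alpha),$$
and $\sum|q_m|\le e^{o(N)}$ by Lemma 1. ∎

## 3. The dimension count

**Proposition 4.** *Let $U$ be a wave of phase $\theta$ with $|\hat U(0)|=1$. For $0<|m|\le N/2$, put*
$$\eta_m=\min\{\|2\theta-k\alpha\|:\ |m|/3\le|k|\le3|m|\}.$$
*Then $\eta_m^2\,|\hat U(m)|\le e^{-h|m|/6+o(N)}$.*

*Proof.* Consider the three waves
$$U_0=U,\qquad U_1=e_{-m}U,\qquad U_2=\bar U_1 .$$
Their phases are $\theta$, $\theta+m\alpha$ and $-\theta-m\alpha$. Their zeroth coefficients have moduli $1$, $|\hat U(m)|$ and $|\hat U(m)|$.

Let $K=\lfloor|m|/3\rfloor$. We look for trigonometric polynomials $p_0,p_1,p_2$ of degree at most $K$ such that
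$$F=p_0U_0+p_1U_1+p_2U_2\quad\text{satisfies}\quad\hat F(k)=0\ \text{ for }|k|\le3K/2 .$$
There are $6K+3$ unknowns. Since $F$ is $\mathbb C^2$-valued, there are at most $2(3K+1)=6K+2$ equations. So there is a solution whose largest coefficient has modulus $1$. The remaining coefficients of $F$ are $O(|m|(|m|+|k|))$, and hence
$$\|F\|_{-h}\le e^{-h|m|/2+o(N)} .$$

Apply Lemma 2 to that largest coefficient, relabelling the waves if necessary. Up to sign, the numbers defining $\eta$ are among
$$(m+l)\alpha,\qquad2\theta+(m+l)\alpha,\qquad2\theta+(2m+l)\alpha\qquad(|l|\le2|m|/3).$$
Thus $\eta\ge e^{-o(N)}\eta_m$, and
$$\eta_m^2\min(1,|\hat U(m)|)\le e^{h|m|/3-h|m|/2+o(N)} .$$
Since $|\hat U(m)|\le C_0(1+N)$, the claim follows. ∎

**Proof of Theorem A(a).** Every $k$ of large modulus with $\|2\theta-k\alpha\|\le e^{-\varepsilon|k|}$ is a resonance. Indeed, for $l\ne k$ with $|l|\le|k|$,
$$\|2\theta-l\alpha\|\ge\|(k-l)\alpha\|-e^{-\varepsilon|k|}>e^{-\varepsilon|k|}.$$
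By hypothesis, no resonance has modulus in $[|m|/3,3|m|]$. So $\eta_m\ge e^{-3\varepsilon|m|}$. Apply Proposition 4 with $N=2|m|$, and note that $h/6-6\varepsilon\ge0.105\,\gamma$. ∎

## 4. From decay to a conjugacy

Let $U$ be a normalized wave of phase $\theta$ such that
$$|\hat U(k)|\le e^{-a|k|+o(N)}\qquad(|k|<N/3).\tag{4}$$
Put $V=\Pi_{N/4}U$, and let $B$ be the matrix with columns $\mathrm{Re}\,V$ and $\mathrm{Im}\,V$. Let $D=\det B$ and $D_0=\hat D(0)$. Replacing $(U,\theta)$ by $(\bar U,-\theta)$ if necessary, we assume $D_0\ge0$. This is the choice of sign in (1).

Write $f\approx g$ if $\|f-g\|_r\le e^{-\gamma N/50+o(N)}$. This relation survives multiplication by factors of $\|\cdot\|_r$-norm $e^{o(N)}$.

**Lemma 5.** *Under (4), the following hold.*

*(i) $TV\approx e(\theta)V$ and $D\approx D_0$.*

*(ii) For $K<M/2$,*
$$\min_{|k|\le M}\|2\theta-k\alpha\|\le e^{o(M)}\Big(D_0+\|V\|_0\|V-\Pi_KV\|_0+e^{-\gamma N/50+o(N)}\Big).$$

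*(iii) If $D_0\ge e^{-o(N)}$, then $W=D^{-1/2}B$ is an analytic map $\mathbb T\to\mathrm{SL}(2,\mathbb R)$ with*
$$W\approx D_0^{-1/2}B,\qquad W(\cdot+\alpha)^{-1}AW\approx R_{-\theta}.$$

*Proof.* (i) By (4), the normalization of $U$, and $h/3\ge(a+h)/4$,
$$\|V\|_a\le e^{o(N)},\qquad\|U-V\|_{-h}\le e^{-(a+h)N/4+o(N)}.\tag{5}$$
The series $G=(T-e(\theta))V=-(T-e(\theta))(U-V)$ therefore satisfies both of these bounds. By Hölder's inequality, $\log\|G\|_s$ is convex in $s$. So $\|G\|_r\le e^{-(a-r)N/4+o(N)}$, and $G\approx0$.

Taking real and imaginary parts gives
$$AB\approx B(\cdot+\alpha)R_{-\theta}.\tag{6}$$
Taking determinants gives $D\approx D(\cdot+\alpha)$. Now $D$ has degree at most $N/2$, and $|e(k\alpha)-1|\ge e^{-o(N)}$ for $0<|k|\le N$. Hence $D\approx D_0$.

(ii) Let $w$ be a coordinate of $V$ with $|\hat w(0)|\ge1/2$, and let $p=\Pi_Kw$. The two coordinates of $\bar wV-w\bar V$ are $0$ and $\pm2iD$. Therefore
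$$\|\bar pU-p\bar U\|_{-h}\le2\|D\|_0+2\|w-p\|_0\|V\|_0+2\|p\|_h\|U-V\|_{-h}.$$
Since $\|p\|_h\le Ne^{hN/4}$, the last term is at most $e^{-aN/4+o(N)}$ by (5). Apply Lemma 2 at scale $M$ to the waves $U$ and $\bar U$, with $k=0$.

(iii) By (i) and the binomial series, $D^{-1/2}\approx D_0^{-1/2}$. So $W\approx D_0^{-1/2}B$, and (6) holds with $W$ in place of $B$. Finally $\det W=1$, so $\|W^{-1}\|_r=\|W\|_r\le e^{o(N)}$. ∎

**Proof of Theorem A(b).** Put $n=|n_j|$, $N=|n_{j+1}|$ and $\ell=\ell_j$, and let $j\to\infty$. Since $\|(n_{j+1}-n_j)\alpha\|\le2\ell$,
$$e^{-o(N)}\le\ell\le e^{-\varepsilon n}.$$
In particular $n=o(N)$. So (4) holds: by part (a) for $|k|>3n$, and trivially for $|k|\le3n$. Part (a) also gives, with $C$ depending only on $\gamma$,
$$\|V\|_0\le Cn,\qquad\|V\|_\varepsilon\le Cne^{3\varepsilon n}\le\ell^{-3-o(1)},\qquad\|V-\Pi_KV\|_0\le Ce^{-aK}\quad(K\ge3n).\tag{7}$$

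*The conjugacy.* Take $K=\lceil3\varepsilon^{-1}\log(1/\ell)\rceil\ge3n$ and $M=3K$. Then $e^{o(M)}=\ell^{-o(1)}$ and $e^{-aK}\le\ell^{30}$. For $|k|\le M$ with $k\ne n_j$,
$$\|2\theta-k\alpha\|\ge\|(k-n_j)\alpha\|-\ell\ge\ell^{o(1)}-\ell\ge\ell .$$
So the minimum in Lemma 5(ii) equals $\ell$, and that lemma gives
$$D_0\ge\ell^{1+o(1)}\ge e^{-o(N)} .$$
Lemma 5(iii) now gives $W$ and the error bound in (1), because $\varepsilon\le r$. By (7), $\|W\|_\varepsilon\le\ell^{-7/2-o(1)}\le\ell^{-4}$.

*The degree.* Apply Lemma 3 to $V$ at scale $7n$, with $K=3n$. By (7) and Lemma 5(i), we get $|V|\ge e^{-o(n)}$ on $\mathbb R$. Write
$$B=\begin{pmatrix}b_1&b_2\\b_3&b_4\end{pmatrix},\qquad\varphi_\pm=(b_1\pm b_4)+i(b_3\mp b_2).$$
On $\mathbb R$ we have $|\varphi_\pm|^2=|V|^2\pm2D$ and $D>0$. Hence $|\varphi_+|>|\varphi_-|$ and $|\varphi_+|\ge e^{-o(n)}$.

The degree of $W$ is the winding number of $b_1+ib_3=(\varphi_++\varphi_-)/2$, which equals that of $\varphi_+$. By (7), $|\varphi_+-\Pi_{3n}\varphi_+|\le Ce^{-3an}<|\varphi_+|$. So it also equals the winding number of $\Pi_{3n}\varphi_+$. This is a trigonometric polynomial of degree at most $3n$, so $|\deg W|\le3n$. ∎

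## 5. The theorems of Han and Schlag

It remains to express $\gamma$ through the dual exponents. The following formula is due to Ge, Jitomirskaya, You and Zhou [GJYZ]; see also [HS, Theorem 1.10] and, for $y=0$, [HP]. We include a short proof which, like that of [HS], uses rational frequencies.

We use two general facts about an invertible analytic cocycle as $p/q\to\alpha\notin\mathbb Q$ [AJS, Theorem 1.5 and Lemma 5.1]. Consider the sum of the top $k$ exponents at frequency $p/q$, as a function of the base point.

- Its mean converges to the corresponding sum at frequency $\alpha$.
- Its supremum is at most that limit plus $o(1)$.

Together these show that each such sum, and hence each exponent, converges in $L^1(\mathbb T)$.

**Proposition 6.** *For irrational $\alpha$ and real $E$,*
$$L(y)=\log|\hat v(d)|+\sum_{j=1}^d\max(\hat L_j,2\pi|y|).$$

*Proof.* Replace $\alpha$ by a reduced fraction $p/q$. The trace $\Delta(z)=\operatorname{tr}A_q(z)$ is $1/q$-periodic. It is therefore a Laurent polynomial in $w=e(-qz)$, with exponents from $-d$ to $d$ and extreme coefficients of modulus $|\hat v(d)|^q$.

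Suppose that $\Delta(z)=2\cos2\pi q\theta$. Then $A_q(z)$ has the eigenvalue $e(q\theta)$. So the equation $\psi_{n+1}+\psi_{n-1}+v(z+np/q)\psi_n=E\psi_n$ has a nonzero solution
$$\psi_n=e(n\theta)\sum_{k\bmod q}g_k\,e(knp/q).$$
Comparing coefficients shows that $u_k=e(-kz)g_k$ solves $\hat H_\theta u=Eu$. Since $u_{k+q}=wu_k$, the number $w$ is one of the eigenvalues $\mu_j(\theta)$ of $\hat A_q(\theta)$.

For all but finitely many $\theta\in\mathbb T$, the $2d$ roots $w$ are distinct. For these $\theta$ and all $z$,
$$|\Delta(z)-2\cos2\pi q\theta|=|\hat v(d)|^q\,|w|^{-d}\prod_{j=1}^{2d}|w-\mu_j(\theta)| .$$

Put $z=x+iy$ and $t=2\pi y$. Take $q^{-1}\log$ and integrate over $x,\theta\in\mathbb T$, using Jensen's formula in $\theta$ on the left and in $x$ on the right. On the left, the $\theta$-integral is $q^{-1}\log$ of the spectral radius of $A_q(z)$. So the exponent at frequency $p/q$ is
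$$L_{p/q}(y)=\log|\hat v(d)|-d\,t+\int_{\mathbb T}\sum_{j=1}^{2d}\max\big(t,\ q^{-1}\log|\mu_j(\theta)|\big)\,d\theta .$$
As $p/q\to\alpha$, the left side tends to $L(y)$ and the integral tends to $\sum_{j\le2d}\max(t,\hat L_j)$. The symmetry $\hat L_{2d+1-j}=-\hat L_j$ finishes the proof. ∎

**Proof of Corollary B.** Put $u(x)=\sum u_ke_k(x)$. By direct substitution, the waves of phase $\theta$ are exactly the series
$$U(x)=2^{-1/2}\big(e(\theta)u(x),\ u(x-\alpha)\big)$$
with $\hat H_\theta u=Eu$ and $u_k=O(1+|k|)$. Moreover $|\hat U(k)|=|u_k|$.

(a) By Proposition 6, the hypotheses imply that $\hat L_d>0$ and that $A$ is subcritical of width $\hat L_d$. A normalized wave exists by §2. Apply Theorem A(b).

(b) Let $E\in\sigma(\hat H_\theta)$ with $\hat L_d>0$. By Proposition 6, $L$ is constant for $2\pi|y|\le\hat L_d$. If the constant were positive, $A$ would be uniformly hyperbolic [A1, Theorem 6]. Then $E$ would lie outside the spectrum of the Schrödinger operator [Jo], which equals $\sigma(\hat H_\theta)$ by Aubry duality. So $A$ is subcritical of width $\hat L_d$.

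By Schnol's theorem [B], spectrally almost every $E$ admits a nonzero solution $u_k=O(1+|k|)$. After translating and scaling, $u_0=1$. The translation adds a multiple of $\alpha$ to $\theta$, which preserves the hypothesis on $\theta$. That hypothesis allows only finitely many resonances, so $u$ decays exponentially by Theorem A(a). ∎

## 6. Every irrational frequency

**Proof of Theorem C.** Fix a normalized wave $U$ of phase $\theta$. Let $q$ run through the continued fraction denominators of $\alpha$, so that $\|k\alpha\|\ge1/(2q)$ for $0<|k|<q$. We pass to subsequences freely.

*Choice of scales.* For fixed $0<c\le1/4$, the scales $N=\lfloor cq\rfloor$ are admissible. Indeed, for $k\le N$ the term $\rho^k/(q\|k\alpha\|)$ is at most $2\rho^k$, and it tends to $0$ for fixed $k$. So (3) follows by dominated convergence.

At most one integer $n$ with $|n|<q/2$ satisfies $\|2\theta-n\alpha\|<1/(4q)$. If there is none, put $n=0$. We may assume that $|n|/q\to\kappa$. If $\kappa=0$, take $c=1/4$. If $\kappa>0$, take $c=\kappa/2$ and reset $n=0$. In both cases,
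$$n=o(N),\qquad\|2\theta-k\alpha\|\ge\frac1{4q}\quad(|k|\le N,\ k\ne n).$$
Proposition 4 gives (4) for $|k|>3|n|$, and (4) is trivial for $|k|\le3|n|$. So Lemma 5 applies. (If we replace $\theta$ by $-\theta$ there, we also replace $n$ by $-n$.) Put $\ell=\|2\theta-n\alpha\|$. Along a subsequence, one of the following two cases holds.

*Case 1: $\ell\ge e^{-o(N)}$.* Lemma 5(ii), with $M=N$ and $K=\lfloor N/4\rfloor$, gives $D_0\ge e^{-o(N)}$. Lemma 5(iii) gives the required conjugacies.

*Case 2: $\ell\le e^{-bN}$ for a fixed $0<b<\gamma/50$.* Write $f\sim g$ if $|f-g|\le e^{-bN+o(N)}$ on the strip $S_r$. Let
$$Y=V\pm e_{-n}\bar V,$$
with the sign chosen so that $|\hat Y(0)|\ge1$. By Lemma 5(i) and the bound on $\ell$, we have $TY\sim e(\theta)Y$. Since $Y$ has degree less than $N/2$, Lemma 3 gives $|Y|\ge e^{-o(N)}$ on $S_r$.

Let $X(z)$ be whichever of $e(nz/2)Y(z)$ and $i\,e(nz/2)Y(z)$ is real on $\mathbb R$. Then $X(z+1)=(-1)^nX(z)$, and $|X|$, $|X'|$ and $|X|^{-1}$ are at most $e^{o(N)}$ on $S_r$. Since $e(\theta-n\alpha/2)=\sigma+O(\ell)$ for some $\sigma=\pm1$,
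$$AX\sim\sigma X(\cdot+\alpha).$$

We complete $X$ to a matrix by the standard $\bar\partial$ correction. With $*$ denoting pointwise complex conjugation, put $Z_0=(-X_2^*,X_1^*)/|X|^2$. Then $\det(X,Z_0)=1$. Differentiating gives $\bar\partial Z_0=gX$, where $g$ is smooth and $1$-periodic, and $|g|\le e^{o(N)}$.

The Cauchy transform on the annulus $S_r/\mathbb Z$ gives a periodic $f$ with $\bar\partial f=g$ in the interior and $|f|\le e^{o(N)}$. So $Z=Z_0-fX$ is holomorphic there, and $\det(X,Z)=1$. Replacing $Z(z)$ by $(Z(z)+Z(z^*)^*)/2$, we may assume that $Z$ is real on $\mathbb R$.

Let $W_0=(X,Z)$. The matrix $W_0(\cdot+\alpha)^{-1}AW_0$ has determinant $1$, norm at most $e^{o(N)}$, and first column $\sim(\sigma,0)$. Hence, in the interior of $S_r$,
$$W_0(\cdot+\alpha)^{-1}AW_0\sim\begin{pmatrix}\sigma&\xi\\0&\sigma\end{pmatrix},\qquad|\xi|\le e^{o(N)} .$$
Take $W=W_0\operatorname{diag}(e^{bN/4},e^{-bN/4})$. This multiplies the upper right entry by $e^{-bN/2}$ and the lower left entry by $e^{bN/2}$. Therefore
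$$|W(\cdot+\alpha)^{-1}AW-\sigma I|\le e^{-bN/2+o(N)}\to0 .$$
Passing to a subsequence on which $\sigma$ is constant finishes the proof. ∎
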